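\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{fact*}{Fact}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}_1}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The circle problem for a random lattice]{The circle problem for a random lattice, Stein's method, and Brownian motion on the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem for the number of points of a random unimodular lattice in a ball, when the dimension $n$ and the volume $V$ tend to infinity at arbitrary rates. This was known for subexponential $V$. The Brownian limit found by Str\"ombergsson and S\"odergren turns out to hold exactly when $V\leq (e/2+o(1))^n$. For larger balls the count is still Gaussian, with a smaller and explicit variance. We also find the limit law of the Epstein zeta function near its central point. The proof uses Stein's method with an exchangeable pair coming from Brownian motion on the space of lattices, and needs no moment of order higher than four.
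\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the error term in the circle problem for a random lattice of large dimension. Let $L\subset\R^n$ be a Haar distributed lattice of covolume one, and let $B_V$ be the ball of volume $V$ centered at the origin. We compare the law of
\begin{equation}
R_L(V)=\#\{v\in L\setminus\{0\}: v\in B_V\}-V
\end{equation}
with the centered Gaussian law of variance
\begin{equation}\label{eq:sigma}
\sigma_n(V)^2=\frac{4V}{\pi}\arcsin\left(\min\left\{1,\frac{e}{2}V^{-1/n}\right\}\right).
\end{equation}
Note that $\sigma_n(V)^2=2V$ as long as $V\leq(e/2)^n$. We show that, after division by $\sigma_n(V)$, the Wasserstein distance between the two laws tends to zero whenever $n$ and $V$ both tend to infinity.

\vspace{0.3cm}

For fixed $V$, the number of pairs $\pm v$ in $B_V$ is asymptotically Poisson. This is due to Rogers \cite{rogers2}; see \cite{sod1} for the process version and \cite{kim} for volumes of order $n$. Str\"ombergsson and S\"odergren \cite{ss} proved that $t\mapsto(2V)^{-1/2}R_L(tV)$ converges to Brownian motion if $V\to\infty$ and $V=e^{o(n)}$. They also showed that their method, the method of moments, can go no further: the $k$th moment has a Gaussian limit only up to volumes $e^{c_kn}$, and $c_k\to0$ as $k\to\infty$. Whether the limit theorem itself survives for faster growth was left open. The theorem of \cite{ss} has since been carried over to other families of lattices (see e.g.\ \cite{agh}), but to our knowledge no limit law was known for exponentially large volumes. We answer the question for all growth rates.

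\vspace{0.3cm}

The approach is taken from Webb's work \cite{webb} on the circular $\beta$-ensemble, which builds on \cite{fulman,ds}. There an exchangeable pair is produced by a reversible diffusion whose generator acts in a simple way on linear statistics, and Stein's method then reduces a central limit theorem to a few moments of low order. This is what the lattice problem calls for, since its high moments are dominated by rare lattices. We replace circular Dyson Brownian motion by Brownian motion on the space of lattices. Its generator maps radial linear statistics exactly to radial linear statistics. The use of the Laplacian of a manifold in Stein's method goes back to Meckes \cite{meckes}, and the form of the argument in which one inverts the generator is that of \cite{np,ledoux,llw}.

\vspace{0.3cm}

Two further ingredients are needed. The first is a bound for the fourth cumulant of lattice sums in terms of the $L^4$ norms of the test function and of its Fourier transform. The second is to remove, before applying Stein's method, the frequencies lying in the ball of volume one, where the dual lattice has only boundedly many points. The Fourier transform of $\one_{B_V}$ has almost all of its $L^2$ mass outside a ball of volume roughly $(e/2)^n/V$. The removal therefore starts to affect the variance at $V=(e/2)^n$, and this explains \eqref{eq:sigma}.

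\vspace{0.3cm}

The paper is organized as follows. Section \ref{sec:main} contains the definitions and the main result. In Section \ref{sec:stein} we construct the exchangeable pair and compute the action of the generator. Section \ref{sec:moments} contains the moment estimate, and Section \ref{sec:proof} the proof of the main result. In Section \ref{sec:epstein} we apply the same method to the Epstein zeta function at the center of the critical strip.

\section{Random lattices, the Wasserstein distance, and the main result}\label{sec:main}

Throughout, $n\geq16$. The letter $C$ and the symbols $O(\cdot)$ and $\asymp$ refer to absolute constants unless we say otherwise.

\begin{definition}
A random lattice is a lattice $L=g\Z^n$ drawn from the invariant probability measure on $\mathrm{SL}_n(\R)/\mathrm{SL}_n(\Z)$. The centered Siegel transform of $f\in L^1(\R^n)$ is the random variable
\begin{equation}
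Sf=Sf(L)=\sum_{v\in L\setminus\{0\}}f(v)-\int_{\R^n}f(x)dx.
\end{equation}
\end{definition}

In particular $R_L(V)=S\one_{B_V}$.

\begin{definition}
For integrable real random variables $F$ and $G$, the Wasserstein-1 distance of their laws is
\begin{equation}
\W(F,G)=\sup\{|\E h(F)-\E h(G)|:\ h:\R\to\R \text{ is $1$-Lipschitz}\}.
\end{equation}
\end{definition}

We write $Z$ for a standard real Gaussian.

\begin{theorem}\label{th:main}
For all $n\geq16$ and $V\geq1$, with $\sigma_n(V)$ as in \eqref{eq:sigma},
\begin{equation}
\W\left(\frac{R_L(V)}{\sigma_n(V)},Z\right)\leq C\left(n^{-1/8}+V^{-1/12}\right).
\end{equation}
\end{theorem}

The same estimates give the exact range of validity of the theorem of \cite{ss}.

\begin{corollary}\label{cor:bm}
Let $V_n\to\infty$. The process $t\mapsto(2V_n)^{-1/2}R_L(tV_n)$ converges in law to standard Brownian motion in the Skorokhod space $D[0,1]$ if and only if
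\begin{equation}\label{eq:threshold}
\limsup_{n\to\infty}V_n^{1/n}\leq e/2.
\end{equation}
\end{corollary}

\begin{remark}
The variance of $R_L(V)$ is $2V(1+O(2^{-n/2}))$ for every $V$, by \eqref{eq:cov} below. Above the threshold, a part of it is carried by rare lattices and is absent from the limit law. If $V^{1/n}\to\infty$, then $\sigma_n(V)^2\sim\frac{2e}{\pi}V^{1-1/n}$.
\end{remark}

\section{Stein's method and Brownian motion on the space of lattices}\label{sec:stein}

We first collect some standard facts and fix notation for radial functions. We then introduce the exchangeable pair and derive the identity on which the proof rests.

\subsection{Siegel transforms}
All test functions are even. We write $\Vert\cdot\Vert_p$ for the norm of $L^p(\R^n)$ and set $\hat f(w)=\int f(x)e^{-2\pi ix\cdot w}dx$.

\begin{fact*}[Siegel \cite{siegel}, Rogers \cite{rogers1}]
If $f\in L^1$, then $\E Sf=0$ and $\E|Sf|\leq2\Vert f\Vert_1$. If $f,g\in L^1\cap L^2$ are even, then
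\begin{equation}\label{eq:rogers2}
\E(Sf\,Sg)=2\sum_{\substack{a,b\geq1\\ \gcd(a,b)=1}}\int f(ax)g(bx)dx.
\end{equation}
\end{fact*}

The term $(a,b)$ is at most $(ab)^{-n/2}\Vert f\Vert_2\Vert g\Vert_2$ in absolute value. Hence
\begin{equation}\label{eq:cov}
\E(Sf\,Sg)=2\int fg+O\left(2^{-n/2}\Vert f\Vert_2\Vert g\Vert_2\right),
\end{equation}
and $S$ extends to a bounded operator on even $L^2$ functions. Let $L^*$ be the dual lattice, which has the same law as $L$. Poisson summation gives
\begin{equation}\label{eq:poisson}
Sf(L)=S\hat f(L^*)
\end{equation}
for even Schwartz functions. By density, this holds almost surely for each even $f\in L^2$.

\vspace{0.3cm}

Let $\omega_n$ be the volume of the unit ball and put $u=u(x)=\log(\omega_n|x|^n)$. We write a radial function as $f(x)=e^{-u/2}\varphi(u)$ and call $\varphi$ its \emph{profile}. Then
\begin{equation}\label{eq:profile}
\Vert f\Vert_p^p=\int_\R|\varphi(u)|^pe^{(1-p/2)u}du.
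\end{equation}
The dilations $U_sf(x)=e^{s/2}f(e^{s/n}x)$ act on profiles by $\varphi\mapsto\varphi(\cdot+s)$. They are unitary on $L^2$, and $\widehat{U_sf}=U_{-s}\hat f$. We denote their generator by $D$, and define $H$ by
\begin{equation}
D=\frac1n\,x\cdot\nabla+\frac12,\qquad H=\frac14-D^2.
\end{equation}

\subsection{Stein's method}
We use the following classical fact; see \cite[Lemma 2.4]{cgs}.

\begin{fact*}[Stein]
If $h$ is $1$-Lipschitz, the equation $2\psi'(x)-x\psi(x)=h(x)-\E h(\sqrt2Z)$ has a solution $\psi\in C^1(\R)$ with $\sup|\psi'|\leq C$.
\end{fact*}

Suppose that $F,T$ are square integrable, and that
\begin{equation}\label{eq:kernel}
\E(F\psi(F))=\E(T\psi'(F))
\end{equation}
for all $\psi\in C^1$ with bounded derivative. Taking $\psi(x)=x$ gives $\E T=\E F^2$. Taking the solution of Stein's equation then gives
\begin{equation}\label{eq:steinbound}
\W(F,\sqrt2Z)\leq C\,\E|T-2|\leq C\left(|\E F^2-2|+\sqrt{\Var T}\right).
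\end{equation}

\subsection{Brownian motion on the space of lattices}
Let $X_1,\dots,X_m$, with $m=(n-1)(n+2)/2$, be a Hilbert--Schmidt orthonormal basis of the traceless symmetric matrices. Each of them acts on functions by $X_\alpha f(x)=\frac{d}{ds}f(e^{sX_\alpha}x)|_{s=0}$, and in the same way on functions of a lattice. Brownian motion on the space of lattices is the diffusion with generator $\sum_\alpha X_\alpha^2$. Only its short time behavior matters here, so it suffices to take one step of the approximating random walk:
\begin{equation}
L_t=\exp(\varepsilon\sqrt t\,X_\alpha)L.
\end{equation}
Here $\varepsilon\in\{-1,1\}$ and $\alpha\in\{1,\dots,m\}$ are uniform, and $\varepsilon,\alpha,L$ are independent. The pair $(L,L_t)$ is exchangeable, since the law of $L$ is invariant and the step has the same law as its inverse.

\begin{lemma}\label{le:generator}
Let $Y_\alpha(x)=x\cdot X_\alpha x/|x|^2$. For every radial Schwartz function $g$,
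\begin{equation}\label{eq:generator}
X_\alpha g=nY_\alpha\left(D-\tfrac12\right)g,\qquad \sum_{\alpha=1}^mX_\alpha^2g=-n(n-1)Hg.
\end{equation}
If $g$ is real and $f=Hg$, then \eqref{eq:kernel} holds for $F=Sf$ and
\begin{equation}\label{eq:T}
T=\frac1{n(n-1)}\sum_{\alpha=1}^mS(X_\alpha f)\,S(X_\alpha g).
\end{equation}
\end{lemma}

\begin{proof}
Write $\mathcal E=x\cdot\nabla=n(D-\frac12)$. Since $g$ is radial, $X_\alpha g=Y_\alpha\mathcal Eg$. Differentiating once more,
\[
X_\alpha^2g=Y_\alpha^2\,\mathcal E^2g+2\left(\frac{|X_\alpha x|^2}{|x|^2}-Y_\alpha^2\right)\mathcal Eg.
\]
We have $\sum_\alpha Y_\alpha^2=1-\frac1n$ and $\sum_\alpha|X_\alpha x|^2=(\frac{n+1}2-\frac1n)|x|^2$. Thus
\[
\sum_\alpha X_\alpha^2g=\left(1-\frac1n\right)(\mathcal E^2+n\mathcal E)g=-n(n-1)Hg.
\]

Let $G=Sg$, and let $F_t,G_t$ be the values of $F,G$ at $L_t$. Exchangeability gives $\E[(G_t-G)(\psi(F_t)+\psi(F))]=0$, that is,
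\begin{equation}\label{eq:antisym}
2\,\E[(G_t-G)\psi(F)]+\E[(G_t-G)(\psi(F_t)-\psi(F))]=0.
\end{equation}
Now $Sg(e^{sX_\alpha}L)=S(g\circ e^{sX_\alpha})(L)$, the map $s\mapsto g\circ e^{sX_\alpha}$ is smooth with values in $L^2$, and $S$ is bounded. So as $t\to0$ we have, in mean square,
\[
\frac{\E(G_t-G\,|\,L)}t\to\frac1{2m}\sum_\alpha S(X_\alpha^2g)=-\frac{n(n-1)}{2m}F,\qquad \frac{G_t-G}{\sqrt t}\to\varepsilon S(X_\alpha g),
\]
and likewise $(F_t-F)/\sqrt t\to\varepsilon S(X_\alpha f)$. Divide \eqref{eq:antisym} by $t$ and let $t\to0$. Since $\psi'$ is bounded and continuous, we obtain \eqref{eq:kernel}.
\end{proof}

\section{Moment estimates for Siegel transforms}\label{sec:moments}

To bound $\Var T$ we need fourth moments. We start from the mean value formula in the following form.

\begin{theorem}[Siegel \cite{siegel}, Rogers \cite{rogers1}, Schmidt \cite{schmidt}]\label{th:rogers}
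Let $1\leq r<n$. For integrable $\rho:(\R^n)^r\to\R$,
\[
\E\sum_{\substack{x_1,\dots,x_r\in L\\ \mathrm{linearly\ independent}}}\rho(x_1,\dots,x_r)=\int\rho.
\]
Moreover, the number of points of $L$ in a bounded set has a finite moment of order $r$.
\end{theorem}

For centered random variables $F_1,\dots,F_4$, let $\kappa(F_1,\dots,F_4)$ be the fourth cumulant. It equals $\E(F_1F_2F_3F_4)$ minus the sum of $\E(F_iF_j)\E(F_kF_l)$ over the three pairings.

\begin{proposition}\label{pr:cumulant}
For real even Schwartz functions $f_1,\dots,f_4$,
\begin{equation}
|\kappa(Sf_1,\dots,Sf_4)|\leq C\prod_{i=1}^4\left(\Vert f_i\Vert_4+\Vert\hat f_i\Vert_4\right)+C\,2^{-n/2}\prod_{i=1}^4\Vert f_i\Vert_2.
\end{equation}
\end{proposition}

\begin{proof}
Let $k\leq4$, and let $\Lambda\subset\Z^k$ be a primitive sublattice of rank $r$. Choose a basis of $\Lambda$, write it as the columns of a $k\times r$ matrix, and let $b_1,\dots,b_k\in\Z^r$ be the rows of this matrix. For $\mathbf x\in(\R^n)^r$ put $b_i\mathbf x=\sum_jb_{ij}x_j$, and define
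\[
I(\Lambda;f_1,\dots,f_k)=\int_{(\R^n)^r}\prod_{i=1}^kf_i(b_i\mathbf x)\,d\mathbf x.
\]
This is $\mathrm{covol}(\Lambda)^{-n}$ times the integral of $f_1\otimes\dots\otimes f_k$ over the subspace $\Lambda\otimes\R^n$. The lattice $\Lambda^\perp$ of integer vectors orthogonal to $\Lambda$ has the same covolume as $\Lambda$. Fourier inversion therefore gives
\begin{equation}\label{eq:dualI}
I(\Lambda;f_1,\dots,f_k)=I(\Lambda^\perp;\hat f_1,\dots,\hat f_k).
\end{equation}

Every $k$-tuple of nonzero vectors of $L$ can be written uniquely as $(b_i\mathbf x)_{i\leq k}$, where $\Lambda$ has no zero row and $x_1,\dots,x_r\in L$ are linearly independent. By Theorem \ref{th:rogers}, the expectation of $\prod_i\sum_{v\neq0}f_i(v)$ is the sum of $I(\Lambda)$ over all $\Lambda$ without zero rows. This is Rogers' expansion. It converges absolutely: a ball of radius $\frac12$ contains at most as many points of $L$ as the centered unit ball, so $\sum_v|f_i(v)|$ has a finite fourth moment.

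If $\Lambda$ contains the coordinate vector $e_i$, then $\Z e_i$ splits off and $I(\Lambda)$ has the factor $\int f_i$. By inclusion--exclusion, centering removes exactly these terms. Hence
\[
\E(Sf_1Sf_2Sf_3Sf_4)=\sum_\Lambda I(\Lambda;f_1,\dots,f_4),
\]
where the sum is over primitive $\Lambda\subset\Z^4$ such that neither $\Lambda$ nor $\Lambda^\perp$ contains a coordinate vector. Such a $\Lambda$ has rank $1$, $2$ or $3$.

\vspace{0.2cm}

\emph{Ranks $1$ and $3$.} If $\Lambda=\Z(a_1,\dots,a_4)$, all $a_i$ are nonzero, and H\"older's inequality gives $|I(\Lambda)|\leq\prod_i|a_i|^{-n/4}\Vert f_i\Vert_4$. These terms add up to at most $C\prod\Vert f_i\Vert_4$. By \eqref{eq:dualI}, the terms of rank $3$ add up to at most $C\prod\Vert\hat f_i\Vert_4$.

\vspace{0.2cm}

In rank $2$, no three rows are parallel, since otherwise $\Lambda$ would contain a coordinate vector. Three cases remain.

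\vspace{0.2cm}

\emph{Two pairs of parallel rows.} Then $\Lambda$ is the direct sum of two lattices of rank one, supported on complementary pairs of coordinates. By \eqref{eq:rogers2}, these terms add up exactly to the sum over pairings that is subtracted in $\kappa$.

\vspace{0.2cm}

\emph{Exactly one pair of parallel rows,} say $b_3$ and $b_4$. Then
\[
\Lambda=\{(y_1,y_2,ay_3,by_3):\ y\in\Z^3,\ c\cdot y=0\}
\]
for primitive vectors $(a,b)$ and $c=(c_1,c_2,c_3)$ with no zero entry. Put $h(x)=f_3(ax)f_4(bx)$, so that $\Vert h\Vert_2\leq|ab|^{-n/4}\Vert f_3\Vert_4\Vert f_4\Vert_4$. By \eqref{eq:dualI} with $k=3$, H\"older's inequality and Plancherel's theorem,
\begin{align*}
|I(\Lambda)|&=\left|\int\hat f_1(c_1w)\hat f_2(c_2w)\hat h(c_3w)dw\right|\\
&\leq|abc_1c_2|^{-n/4}|c_3|^{-n/2}\Vert\hat f_1\Vert_4\Vert\hat f_2\Vert_4\Vert f_3\Vert_4\Vert f_4\Vert_4.
\end{align*}
The sum of the numerical factors over $a,b,c$ is at most $C$.

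\vspace{0.2cm}

\emph{No parallel rows.} The minors $p_{ij}=\det(b_i,b_j)$ are nonzero integers. They determine $\Lambda$ and satisfy $p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0$. Let $M$ be the largest of the absolute values of these three products. Then $M\geq2$, since three numbers $\pm1$ cannot add up to zero. For each pairing, the Cauchy--Schwarz inequality gives $|I(\Lambda)|\leq|p_{ij}p_{kl}|^{-n/2}\prod\Vert f_i\Vert_2$. As all $|p_{ij}|\leq M$, at most $(2M+1)^6$ lattices share a given $M$. Finally,
\[
\sum_{M\geq2}(2M+1)^6M^{-n/2}\leq C\,2^{-n/2}\qquad(n\geq16).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We first turn Lemma \ref{le:generator} and Proposition \ref{pr:cumulant} into a normal approximation bound for general radial functions, and then apply it to the ball. Let $\B$ be the Banach space of real radial functions for which
\begin{equation}
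\Vert f\Vert_*=\Vert f\Vert_4+\Vert\hat f\Vert_4+n^{-1/2}\Vert f\Vert_2
\end{equation}
is finite. Radial Schwartz functions are dense in $\B$, as one sees by convolving with a Gaussian and then multiplying by a Gaussian. The group $U_s$ is strongly continuous on $\B$, and $\Vert U_sf\Vert_*\leq e^{|s|/4}\Vert f\Vert_*$. We put $N(f)=\Vert f\Vert_*+\Vert Df\Vert_*$.

\subsection{The variance of $T$}

\begin{lemma}\label{le:varT}
In the setting of Lemma \ref{le:generator}, $\sqrt{\Var T}\leq CN(f)N(g)$.
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ denote the average over the unit sphere. For a standard Gaussian vector $\xi$ we have $\E[(\xi\cdot X_\alpha\xi)(\xi\cdot X_\beta\xi)]=2\delta_{\alpha\beta}$ and $\E(\xi\cdot X_\alpha\xi)^4\leq60$. In polar coordinates this gives
\[
\langle Y_\alpha Y_\beta\rangle=\frac{2\delta_{\alpha\beta}}{n(n+2)},\qquad\langle Y_\alpha^4\rangle\leq\frac{60}{n^4}.
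\]
Also $\widehat{X_\alpha f}=-X_\alpha\hat f$ and $\widehat{Df}=-D\hat f$. The first formula in \eqref{eq:generator}, applied to $f$ and to $\hat f$, now yields
\begin{equation}\label{eq:Xf}
\Vert X_\alpha f\Vert_4+\Vert\widehat{X_\alpha f}\Vert_4+n^{-1/2}\Vert X_\alpha f\Vert_2\leq CN(f).
\end{equation}
The same holds for $g$. With $F_\alpha=S(X_\alpha f)$ and $G_\alpha=S(X_\alpha g)$,
\begin{align*}
n^2(n-1)^2\Var T=\sum_{\alpha,\beta}\Big[&\kappa(F_\alpha,G_\alpha,F_\beta,G_\beta)+\E(F_\alpha F_\beta)\E(G_\alpha G_\beta)\\
&+\E(F_\alpha G_\beta)\E(G_\alpha F_\beta)\Big].
\end{align*}
By Proposition \ref{pr:cumulant} and \eqref{eq:Xf}, each of the $m^2$ cumulants is $O(N(f)^2N(g)^2)$. The covariances vanish for $\alpha\neq\beta$, by \eqref{eq:rogers2} and the orthogonality of the $Y_\alpha$. For $\alpha=\beta$, the products of covariances are $O(n^2N(f)^2N(g)^2)$, by \eqref{eq:cov} and \eqref{eq:Xf}. As $m\leq n^2$, the claim follows.
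\end{proof}

\subsection{Inverting the generator}
For $a\geq\frac12$, define
\begin{equation}
P_a=\int_\R\frac a2e^{-a|s|}U_s\,ds=a^2(a^2-D^2)^{-1}.
\end{equation}
These operators commute with each other and with the Fourier transform, and they are contractions on $L^2$. On $\B$, the bound on $U_s$ gives
\begin{equation}\label{eq:Pa}
\Vert P_a\Vert\leq2,\qquad\Vert DP_a\Vert\leq2a,\qquad D^2P_a=a^2(P_a-1).
\end{equation}

\begin{proposition}\label{pr:criterion}
Let $f\in\B$ with $\Vert f\Vert_2=1$, and let $\frac12\leq a\leq b$. Then
\begin{equation}
\W(Sf,\sqrt2Z)\leq C\left(\frac ba\Vert f\Vert_*^2+\Vert f-P_bf\Vert_2+\left(1-\frac1{4a^2}\right)\Vert P_af\Vert_2\right).
\end{equation}
\end{proposition}

\begin{proof}
For a real radial Schwartz function $g$, Lemmas \ref{le:generator} and \ref{le:varT} and \eqref{eq:steinbound} give
\begin{equation}\label{eq:core}
\W(SHg,\sqrt2Z)\leq C\left(|\E(SHg)^2-2|+N(Hg)N(g)\right).
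\end{equation}
Both sides are continuous in the graph norm of $D^3$ on $\B$. Schwartz functions are dense in the domain of $D^3$ for this norm. Indeed, for $k\in C_c^\infty(\R)$ the operator $\int k(s)U_sds$ maps $\B$ boundedly into that domain and preserves Schwartz functions, and we may let $k$ run through an approximate identity. So \eqref{eq:core} holds on the whole domain.

Take $g=a^{-2}P_aP_bf$. By \eqref{eq:Pa}, it lies in the domain of $D^3$, and
\[
Hg=\left[1-\left(1-\frac1{4a^2}\right)P_a\right]P_bf,\qquad N(g)\leq\frac Ca\Vert f\Vert_*,\qquad N(Hg)\leq Cb\Vert f\Vert_*.
\]
Put $\eta=\Vert f-Hg\Vert_2$. Then $\eta\leq\Vert f-P_bf\Vert_2+(1-\frac1{4a^2})\Vert P_af\Vert_2\leq3$. By \eqref{eq:cov}, we have $\E|Sf-SHg|\leq C\eta$ and $|\E(SHg)^2-2|\leq C(\eta+2^{-n/2})$. Since $2^{-n/2}\leq n^{-1}\leq\Vert f\Vert_*^2$, the proposition follows from \eqref{eq:core}.
\end{proof}

\subsection{The Fourier transform of the ball}
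Fix $V\geq1$, and write
\[
\nu=\frac n2,\qquad \sigma=\sigma_n(V),\qquad y=\frac2eV^{1/n},\qquad \bar y=\max\{1,y\}.
\]
Then $\sigma^2\asymp V/\bar y$. The ball of radius $\rho$ has Fourier transform $(\rho/|w|)^\nu J_\nu(2\pi\rho|w|)$. Hence $\widehat{\one_{B_V}}$ has the profile
\begin{equation}\label{eq:chi}
\chi(u)=\sqrt V\,J_\nu(x_0e^{u/n}),\qquad x_0=2\Gamma(\nu+1)^{1/\nu}V^{1/n}.
\end{equation}
By Stirling's formula, $\nu y\leq x_0\leq\nu y(1+O(\frac{\log n}n))$.

We use three properties of the Bessel function. First, $n\int_0^\infty J_\nu(x)^2\frac{dx}x=1$, which is Plancherel's theorem for the ball. Second, $|J_\nu|\leq\nu^{-1/3}$ on $[0,\infty)$, by \cite{landau}. Third, for $x\geq x_1:=(1+n^{-1/2})\nu$ we have Debye's approximation
\begin{equation}\label{eq:debye}
J_\nu(x)=\sqrt{\frac2{\pi p}}\left(\cos\theta+O\left(\frac{x^2}{p^3}\right)\right),
\end{equation}
where $p=\sqrt{x^2-\nu^2}$ and $\theta=p-\nu\arccos\frac\nu x-\frac\pi4$, so that $\theta'=p/x$. This is the Liouville--Green approximation \cite[Ch.~6, Theorem 2.2]{olver} for Bessel's equation in the variable $\log x$. Its error control function has variation $O(x^2/p^3)$ on $[x,\infty)$, and $x^2/p^3=O(n^{-1/4})$ for $x\geq x_1$.

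\begin{lemma}\label{le:bessel}
We have
\begin{align}
|\chi(u)|&\leq C\sigma n^{-1/3}e^{|u|/2n}\qquad(u\in\R),\label{eq:b1}\\
\int_0^\infty\chi(u)^2du&=\frac{\sigma^2}2\left(1+O(n^{-1/4})\right).\label{eq:b2}
\end{align}
If $y\geq2$, then $\Psi(u)=\int_u^\infty\chi$ satisfies
\begin{equation}\label{eq:b3}
|\Psi(u)|\leq C\sigma n^{-1/2}y^{-1}e^{-3u/2n}\qquad(u\geq0).
\end{equation}
\end{lemma}

\begin{proof}
Using the bound from \cite{landau} for $x\leq2\nu$ and \eqref{eq:debye} for $x\geq2\nu$, we get $J_\nu(x)^2\leq Cn^{-2/3}\min\{1,\nu/x\}$. This implies \eqref{eq:b1}.

For \eqref{eq:b2}, we claim that for every $z>0$,
\begin{equation}\label{eq:tail}
n\int_z^\infty J_\nu(x)^2\frac{dx}x=\frac2\pi\arcsin\left(\min\left\{1,\frac\nu z\right\}\right)\left(1+O(n^{-1/4})\right).
\end{equation}
If $z\geq x_1$, insert $J_\nu^2=(1+\cos2\theta+O(n^{-1/4}))/(\pi p)$. The main term is
\[
n\int_z^\infty\frac{dx}{\pi xp}=\frac2\pi\arcsin\frac\nu z.
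\]
The oscillating term is $\frac n\pi\int_z^\infty p^{-2}\theta'\cos2\theta\,dx$. By the second mean value theorem it is $O(n/p(z)^2)=O(n^{-1/2}\nu/z)$. If $z<x_1$, the left side of \eqref{eq:tail} lies between its value at $x_1$ and $1$, and both sides are $1+O(n^{-1/4})$. This proves the claim. Now take $z=x_0$ and multiply by $V$. Replacing $\nu/x_0$ by $1/y$ costs a factor $1+O(\sqrt{\log n/n})$, and \eqref{eq:b2} follows.

Finally, let $z\geq2\nu$. In $\int_z^\infty J_\nu(x)\frac{dx}x$, the main term of \eqref{eq:debye} gives a constant times $\int_z^\infty p^{-3/2}\theta'\cos\theta\,dx=O(z^{-3/2})$. The error term gives $O(\int_z^\infty x^{-5/2}dx)=O(z^{-3/2})$. Thus $|\Psi(u)|\leq C\sqrt Vn(x_0e^{u/n})^{-3/2}$, which is \eqref{eq:b3}.
\end{proof}

\subsection{The Wasserstein-1 distance}\label{sec:wass}
Split $\one_{B_V}=f_0+f_1$, where $\hat f_0$ has the profile $\chi\one_{u\leq0}$ and $\hat f_1$ has the profile $\chi_+=\chi\one_{u>0}$. By \eqref{eq:profile} and \eqref{eq:b1},
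\begin{equation}\label{eq:norms}
\Vert\hat f_0\Vert_1+\Vert\hat f_0\Vert_{4/3}+\Vert\hat f_1\Vert_4\leq C\sigma n^{-1/3}.
\end{equation}
By \eqref{eq:poisson}, the first part is negligible:
\begin{equation}\label{eq:f0}
\E|Sf_0|=\E|S\hat f_0|\leq2\Vert\hat f_0\Vert_1\leq C\sigma n^{-1/3}.
\end{equation}
By \eqref{eq:b2}, the second part has $2\Vert f_1\Vert_2^2=\sigma^2(1+O(n^{-1/4}))$. We estimate the three terms of Proposition \ref{pr:criterion} for $f_1$.

\vspace{0.3cm}

The Hausdorff--Young inequality gives $\Vert f_1\Vert_4\leq V^{1/4}+\Vert\hat f_0\Vert_{4/3}$. Moreover, $V^{1/2}\leq C\sigma^2V^{1/n-1/2}\leq C\sigma^2V^{-7/16}$. Together with \eqref{eq:norms}, this shows that
\begin{equation}\label{eq:star}
\Vert f_1\Vert_*^2\leq C\sigma^2\delta,\qquad\text{where }\delta=n^{-2/3}+V^{-7/16}.
\end{equation}

Next, $\Vert U_s\one_{B_V}-\one_{B_V}\Vert_2^2=2V(1-e^{-|s|/2})\leq V|s|$. For $|s|\leq1$, \eqref{eq:b1} then gives
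\[
\Vert\chi_+(\cdot+s)-\chi_+\Vert_{L^2(\R)}^2\leq2V|s|+2\int_{-|s|}^{|s|}\chi^2\leq C\sigma^2\bar y|s|.
\]
The final bound is trivial for $|s|>1$. So $\Vert U_sf_1-f_1\Vert_2\leq C\sigma\sqrt{\bar y|s|}$ for all $s$, and integration in $s$ yields
\begin{equation}\label{eq:high}
\Vert f_1-P_bf_1\Vert_2\leq C\sigma\sqrt{\bar y/b}.
\end{equation}

For the last term, suppose that $y\geq2$. On profiles, $P_a$ is convolution with $k_a(u)=\frac a2e^{-a|u|}$, and $\Vert k_a\Vert_{L^2(\R)}=\sqrt a/2$, $\Vert k_a'\Vert_{L^1(\R)}=a$. As distributions, $\chi_+=\Psi(0)\delta_0-(\Psi\one_{u>0})'$. Hence \eqref{eq:b3} gives
\begin{equation}\label{eq:low}
\Vert P_af_1\Vert_2\leq\frac{\sqrt a}2|\Psi(0)|+a\Vert\Psi\Vert_{L^2(0,\infty)}\leq C\sigma\frac ay.
\end{equation}

Now choose
\[
M=4+\delta^{-2/5},\qquad a=\max\left\{\tfrac12,\bar y/M\right\},\qquad b=M\bar y.
\]
If $a=\frac12$, the last term of Proposition \ref{pr:criterion} vanishes. Otherwise $y>2$, and \eqref{eq:low} applies with $a/y=1/M$. In both cases $b/a\leq M^2$. Applying the proposition to $f_1/\Vert f_1\Vert_2$, we obtain
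\[
\W\left(\frac{Sf_1}{\Vert f_1\Vert_2},\sqrt2Z\right)\leq C\left(M^2\delta+M^{-1/2}+M^{-1}\right)\leq C\delta^{1/5}.
\]
Replacing $\sqrt2\Vert f_1\Vert_2$ by $\sigma$ costs $O(n^{-1/4})$, and adding $Sf_0$ costs $O(n^{-1/3})$ by \eqref{eq:f0}. Since $\delta^{1/5}\leq n^{-1/8}+V^{-1/12}$, this proves Theorem \ref{th:main}.\qed

\subsection{Proof of Corollary \ref{cor:bm}}
Write $V=V_n$. If \eqref{eq:threshold} fails, then $\sigma_n(V)^2/2V$ tends to a limit smaller than one along a subsequence. By Theorem \ref{th:main}, the value of the process at $t=1$ does not converge to $Z$.

Now assume \eqref{eq:threshold}. Let $f_0^t,f_1^t,\chi^t$ be the objects of Section \ref{sec:wass} for the volume $tV$. For fixed $t>0$, \eqref{eq:b2} gives $\Vert f_0^t\Vert_2^2=o(V)$. So a fixed linear combination $f=V^{-1/2}\sum_jc_jf_1^{t_j}$ satisfies
\[
\Vert f\Vert_2^2\to\sum_{i,j}c_ic_j\min\{t_i,t_j\}.
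\]
By \eqref{eq:star} and \eqref{eq:high}, $\Vert f\Vert_*\to0$ and $\Vert f-P_bf\Vert_2=O(b^{-1/2})$, with a constant independent of $n$ and $b$. Apply Proposition \ref{pr:criterion} with $a=\frac12$, and let first $n$ and then $b$ tend to infinity. Together with \eqref{eq:f0}, this proves that the finite-dimensional distributions converge to those of Brownian motion.

For tightness, take $n$ large, so that $x_0\leq Cn$, and consider the grid $t_j=j/\lfloor V\rfloor$, $0\leq j\leq\lfloor V\rfloor$. We have
\[
\chi^t(u)=\sqrt{tV}J_\nu(x_0t^{1/n}e^{u/n}),
\]
so $|\chi^t|\leq C\sqrt Vn^{-1/3}$ uniformly in $t\leq1$. By \eqref{eq:poisson} and Siegel's formula,
\begin{equation}\label{eq:max}
\E\max_j|Sf_0^{t_j}|\leq2\Big\Vert\max_j\big|\widehat{f_0^{t_j}}\big|\Big\Vert_1\leq C\sqrt Vn^{-1/3}.
\end{equation}
Since $|J_\nu|,|J_\nu'|\leq1$, we also have $|\partial_t\chi^t(u)|\leq C\sqrt{V/t}\,e^{|u|/n}$. Therefore $|\chi^t(u)-\chi^s(u)|\leq C\sqrt{V(t-s)}\,e^{|u|/n}$ for $s<t$. Let $s<t$ be grid points, so that $V(t-s)\geq1$, and put $h=f_1^t-f_1^s$. The argument that gave \eqref{eq:norms} and \eqref{eq:star} now gives
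\[
\Vert h\Vert_2+\Vert h\Vert_4+\Vert\hat h\Vert_4\leq C\sqrt{V(t-s)}.
\]
The bound on fourth moments given by Proposition \ref{pr:cumulant} and \eqref{eq:cov} extends to $\B$ by density and Fatou's lemma. Thus $\E(Sh)^4\leq CV^2(t-s)^2$. By Kolmogorov's criterion, the linear interpolation of $t_j\mapsto V^{-1/2}Sf_1^{t_j}$ is tight in $C[0,1]$. By \eqref{eq:max}, so is that of $t_j\mapsto V^{-1/2}R_L(t_jV)$. Finally, the counting function is monotone, so for $t_j\leq t\leq t_{j+1}$,
\[
R_L(t_jV)-2\leq R_L(tV)\leq R_L(t_{j+1}V)+2.
\]
Hence the uniform distance between the process and its interpolation tends to zero in probability.\qed

\section{The Epstein zeta function at the central point}\label{sec:epstein}

The Epstein zeta function $E(L,s)=\sum_{v\in L\setminus\{0\}}|v|^{-2s}$ continues meromorphically to $\C$. Its functional equation relates $(L,s)$ to $(L^*,\frac n2-s)$. Sarnak and Str\"ombergsson \cite{sarnak} studied it for random lattices of large dimension. S\"odergren \cite{sod2} found its limit law at $s=cn$ for $\frac14<c<\frac12$, where the law is not Gaussian and is governed by the shortest vectors. At the center $s=n/4$, exponentially many vectors contribute, and to our knowledge the limit was not known. Proposition \ref{pr:criterion} determines it.

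\begin{definition}
For $|\mathrm{Re}\,z|<n/4$, let
\begin{equation}
\zeta_L(z)=\omega_n^{-2s/n}E(L,s),\qquad s=\frac n4+z.
\end{equation}
Let $\ell=\log(e/2)$, let $W$ be a standard real Brownian motion, and define the random entire function
\begin{equation}
\zeta_\infty(z)=\int_0^\ell e^{-2z\tau}dW(\tau).
\end{equation}
\end{definition}

\begin{theorem}\label{th:epstein}
As $n\to\infty$, $(2n)^{-1/2}\zeta_L$ converges in law to $\zeta_\infty$, in the topology of uniform convergence on compact subsets of $\C$. In particular, $E(L,n/4)/\sqrt{2\ell n\omega_n}$ converges in law to $Z$.
\end{theorem}

\begin{proof}
We restrict $z$ to a fixed disc around the origin and take $n$ large. Constants may depend on the disc. Let $e_z(x)=\omega_n^{-2s/n}|x|^{-2s}$, which has the profile $e^{-2zu/n}$. As tempered distributions, $\widehat{e_z}=c_n(z)e_{-z}$, where
\[
c_n(z)=\omega_n^{-4z/n}\pi^{2z}\frac{\Gamma(n/4-z)}{\Gamma(n/4+z)}.
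\]
We have $c_n(z)c_n(-z)=1$, and $|c_n|=1$ on the imaginary axis. By Stirling's formula, $c_n(z)\to e^{-2\ell z}$ locally uniformly.

We regard profiles as functions of $\tau=u/n$. If $f$ has the profile $\int a(\eta)e^{i\eta\tau}d\eta$, then $\hat f$ has the profile $\int a(\eta)c_n(-i\eta/2)e^{-i\eta\tau}d\eta$. Plancherel's theorem and dominated convergence give the following rule:
\begin{equation}\label{eq:rule}
\begin{gathered}
\text{if the profile of $f$ tends to $\Phi(\tau)$ in $L^2(d\tau)$,}\\
\text{then the profile of $\hat f$ tends to $\Phi(\ell-\tau)$ in $L^2(d\tau)$.}
\end{gathered}
\end{equation}

Let $Q(s,\lambda)=\Gamma(s)^{-1}\int_\lambda^\infty t^{s-1}e^{-t}dt$ and $q_z(x)=e_z(x)Q(s,\pi|x|^2)$. Splitting the Mellin integrals of the Gaussian and of the theta function at $t=1$, as in Riemann's proof of the functional equation, gives
\begin{equation}\label{eq:riemann}
e_z=q_z+c_n(z)\widehat{q_{-z}},\qquad\zeta_L(z)=Sq_z(L)+c_n(z)Sq_{-z}(L^*).
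\end{equation}
The two polar terms of Riemann's formula are exactly the integrals subtracted in $S$. We now remove the short vectors of both $L$ and $L^*$. Put
\[
e_z^0=e_z\one_{u\leq0},\qquad A_z=q_z-e_z^0,\qquad f_z=A_z+c_n(z)\widehat{A_{-z}}.
\]
We check below that $A_z\in L^2$. Then, by \eqref{eq:poisson} and \eqref{eq:riemann},
\begin{equation}\label{eq:zeta}
\zeta_L(z)=Sf_z(L)+Se_z^0(L)+c_n(z)Se_{-z}^0(L^*).
\end{equation}
By \eqref{eq:profile}, the norms $\Vert e_z^0\Vert_1$, $\Vert e_z^0\Vert_{4/3}$ and $\Vert e_z\one_{u>0}\Vert_4$ are bounded. So the last two terms in \eqref{eq:zeta} have bounded first absolute moments. The first identity in \eqref{eq:riemann} gives $f_z=e_z\one_{u>0}-c_n(z)\widehat{e_{-z}^0}$, and by definition $\widehat{f_z}=c_n(z)f_{-z}$. The Hausdorff--Young inequality therefore yields
\begin{equation}\label{eq:fz4}
\Vert f_z\Vert_4+\Vert\widehat{f_z}\Vert_4\leq C.
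\end{equation}

The profile of $A_z$ is $e^{-2z\tau}(Q(s,\lambda)-\one_{\tau\leq0})$, where $\lambda=\pi|x|^2$. Put $\gamma=\mathrm{Re}\,s$. Then $r=\lambda/\gamma$ equals $e^{2\tau-\ell}(1+o(1))$, uniformly in $\tau$. Since $\Gamma(\gamma)/|\Gamma(s)|\to1$, Chernoff's bound for the gamma distribution gives
\begin{align*}
|Q(s,\lambda)|&\leq C(re^{1-r})^\gamma\qquad\text{for }r\geq1,\\
|1-Q(s,\lambda)|&\leq C(re^{1-r})^\gamma\qquad\text{for }r\leq1.
\end{align*}
By dominated convergence, the profile of $A_z$ tends to $e^{-2z\tau}\one_{[0,\ell/2]}(\tau)$ in $L^2(d\tau)$, and its norm is bounded uniformly in $z$. By \eqref{eq:rule}, the profile of $f_z$ tends to $e^{-2z\tau}\one_{[0,\ell]}(\tau)$.

Fix $z_1,\dots,z_k$ and $\beta_1,\dots,\beta_k\in\C$, and set
\[
f=n^{-1/2}\,\mathrm{Re}\sum_j\beta_jf_{z_j},\qquad\Phi(\tau)=\one_{[0,\ell]}(\tau)\,\mathrm{Re}\sum_j\beta_je^{-2z_j\tau}.
\]
Then $\Vert f\Vert_2\to\Vert\Phi\Vert_{L^2(\R)}$, and $\Vert f\Vert_*\to0$ by \eqref{eq:fz4}. In the variable $\tau$, the operator $P_1$ is convolution with the approximate identity $\frac n2e^{-n|\tau|}$, so $\Vert f-P_1f\Vert_2\to0$. Proposition \ref{pr:criterion} with $a=\frac12$ and $b=1$ shows that $Sf$ converges in law to a centered Gaussian of variance $2\Vert\Phi\Vert_{L^2(\R)}^2$. (If $\Phi=0$, this follows directly from \eqref{eq:cov}.) In view of \eqref{eq:zeta}, the finite-dimensional distributions of $(2n)^{-1/2}\zeta_L$ converge to those of $\zeta_\infty$.

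Finally, \eqref{eq:zeta} and \eqref{eq:cov} give $\E|\zeta_L(z)|\leq C\sqrt n$ uniformly on the disc. By Cauchy's formula, the expected supremum of $n^{-1/2}|\zeta_L|$ over any smaller disc is bounded. Tightness follows from Montel's theorem.
\end{proof}

Thus the central value $E(L,n/4)$ is positive with probability tending to $\frac12$. By Hurwitz's theorem, the zeros of $E(L,\frac n4+\cdot)$ converge locally in law to those of $\zeta_\infty$.

\vspace{0.3cm}

We have not tried to optimize the exponents in Theorem \ref{th:main}, and the true rate of convergence remains open. Another natural question is what happens for bodies other than the ball. Proposition \ref{pr:cumulant} holds for all even test functions, but Lemmas \ref{le:generator} and \ref{le:varT} use radial symmetry. It would be interesting to know the analogue of the threshold $(e/2)^n$ for the cube.

\end{document}
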